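\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem*{que}{Question}
\newtheorem*{main}{Main Theorem}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Pure braids of the planar Newtonian $N$-body problem with arbitrary masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A collision-free periodic solution of the planar $N$-body problem traces a pure braid. We prove that for the Newtonian potential, for every $N\ge 4$ and every choice of positive masses, each pure braid is traced by infinitely many periodic solutions. This answers a question of Montgomery for $N\ge4$. If periodicity is only required up to rotation, the negative energy and the angular momentum can be prescribed as well.
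\end{abstract}

\maketitle

\section{Introduction}

When $N$ point masses move periodically in the plane under Newtonian gravity and never collide, their world lines over one period form a pure braid. The conjugacy class of this braid is the free homotopy class of the solution in the space of collision-free configurations, and we say that the solution \emph{realizes} the braid.

Moore \cite{Mr93} proposed to look for solutions class by class, and Montgomery \cite{Mo98} showed that for a strong force potential most classes contain an action minimizer. For the Newtonian potential a collision has finite action, so a minimizing sequence can leave its class. Newtonian solutions with known braids have been obtained mainly in three ways.

\begin{itemize}
\item \textbf{Minimization with symmetry}: after the Figure-Eight of Chenciner and Montgomery \cite{CM00}, Yu \cite{Yu17} constructed $2^{N-3}+2^{[(N-3)/2]}$ simple choreographies of $N$ equal masses. Their braids were determined by Kajihara, Kin and Shibayama \cite{KKS25}; see \cite{KKS23} for another symmetric family.
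\item \textbf{Cabling}: Fontaine and Garc\'ia-Azpeitia \cite{FG21} replaced one body of a relative equilibrium by a tight binary. The resulting braids are reducible.
\item \textbf{Symbolic dynamics near triple collision}: building on \cite{Moe89}, Moeckel and Montgomery \cite{MM15} realized every free homotopy class modulo rotations for three equal or nearly equal masses with small nonzero angular momentum.
\end{itemize}

The general problem is the third of the four open questions in Montgomery's book \cite{Mo24}. In \cite{KKS25} it is described as wide open for $N\ge4$.

\begin{que}
Is every pure braid on $N$ strands realized by a periodic solution of the planar Newtonian $N$-body problem?
\end{que}

We answer it for all $N\ge4$, with no condition on the masses.

\begin{main}
Let $N\ge4$ and let $m_1,\dots,m_N$ be any positive masses. Every pure braid on $N$ strands is realized by infinitely many collision-free periodic solutions of the planar Newtonian $N$-body problem, no two of which are related by scaling, rigid motion, time shift or iteration.
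\end{main}

These solutions are periodic in the inertial frame, and the braid is prescribed in the pure braid group $P_N$, not only modulo its center. Our method does not cover $N=3$, because it needs a binary together with at least two further bodies.

We write the positions of $n$ bodies as $z\in\cc^n$, with center of mass at the origin. They satisfy
\begin{equation}\label{newton}
\ddot z_j=\sum_{l\ne j}m_l\frac{z_l-z_j}{|z_l-z_j|^3}.
\end{equation}
A tight binary looks from afar like a single particle, but at a close encounter with another body it can release or absorb energy and change partners. This suggests the following idealization.

\begin{dfn}
A \textbf{scheme} consists of times $t_k<t_{k+1}$ with $t_{k+L}=t_k+T$, and of $L$-periodic sequences of mass vectors $m^k\in\rr_+^n$ and indices $q_k$, such that $m^{k-1}$ and $m^k$ have the same sum and differ at most in the entries $q_k,q_k+1$.

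A \textbf{chain} is a continuous $T$-periodic path $z$ with the following properties. On each \textbf{arc} $(t_k,t_{k+1})$ it is a collision-free solution of \eqref{newton} with masses $m^k$. At each \textbf{event} $t_k$ the bodies $q_k,q_k+1$, and no others, collide. The velocities of their center of mass and of the other bodies are continuous at $t_k$.
\end{dfn}

The energy may jump at an event, and the collision directions
$$\theta_k^\pm=\lim_{t\to t_k^\pm}\arg(z_{q_k+1}-z_{q_k})$$
need not agree. For $0<\eta<1$ we call a chain \emph{$\eta$-aligned} if $|\theta_k^\pm|<\eta$ and $\Re z_j(t_k)<\Re z_{j+1}(t_k)$ for all $k$ and all $j\ne q_k$. Each arc then starts and ends in the convex set $\{\Re z_1<\dots<\Re z_n\}$, so it defines a pure braid.

\begin{thm}\label{thm1}
Let $n\ge4$.
\begin{enumerate}
\item[(a)] Consider a scheme with $L\ge2$ even, in which every $q_k=1$ and every $m^k$ is non-increasing. For any $\eta$ and any $\beta_0,\dots,\beta_{L-1}\in P_n$, there is an $\eta$-aligned chain whose arcs have the braids $\beta_k$.
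\item[(b)] For any non-increasing masses, every $\beta\in P_n$ is realized by collision-free periodic solutions of \eqref{newton} along which the ratio of the largest to the smallest mutual distance is arbitrarily large.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of the Main Theorem]
Number the bodies so that the masses are non-increasing. This only permutes the free homotopy classes. The supremum of the ratio in Theorem \ref{thm1}(b) is unchanged by scaling, rigid motion, time shift and iteration, so each class contains infinitely many inequivalent solutions.
\end{proof}

Part (a) is what makes an induction on $n$ possible. Starting from a chain of $n$ bodies, we replace one body on each arc by a tight binary, and each event by a three-body encounter. Since the binary changes partners, the resulting braids need not be reducible. The many turns made by the binaries and the triples are arranged to cancel exactly.

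The main analytic task is to construct encounters whose total rotation is prescribed. We obtain them from solutions that follow an eccentric Euler solution for many periods. A Fourier transform shows that the passage near triple collision is nondegenerate for all the masses we need. Scaling symmetry shows that a small transverse oscillation changes the rotation angle by a definite quadratic form.

Several ingredients come from earlier work. The use of small angular momentum and of the spiralling at Euler's configurations is due to Moeckel \cite{Moe89}. The linearization at eccentric Euler solutions was studied in \cite{MSS06,HO16,ZL17}. In particular Mart\'inez, Sam\`a and Sim\'o \cite{MSS06} described the oscillation of a trace of its monodromy, under a nondegeneracy condition of the kind we verify in Lemma \ref{zero}. A binary as a source of energy appears in Mather and McGehee \cite{MM75}, shadowing of collision chains in Bolotin and Negrini \cite{BN13}, and minimization between collinear collisions in Venturelli \cite{Ve08}.

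Section \ref{sec2} proves Theorem \ref{thm1}, assuming one proposition about the three-body problem. Section \ref{sec3} treats prescribed energy and angular momentum. The Appendix proves the three-body proposition.

\textbf{Notations:}
\begin{itemize}
\item $U=\sum_{j<l}m_jm_l/|z_j-z_l|$, $H$ is the energy, $\mu$ is the angular momentum, and $\langle\cdot,\cdot\rangle$ is the mass inner product.
\item $\sigma_p$ are the Artin generators, and $\Delta_q=\sigma_q\sigma_{q+1}\sigma_q$ is the half twist of three adjacent strands. The map $c_p:P_n\to P_{n+1}$ doubles the $p$-th strand. Words are read from left to right.
\item In a triple of bodies with total mass $M$ we often single out an adjacent \emph{pair}. Then $a$ joins the two members of the pair, and $b$ joins their center of mass and the remaining body. Both vectors point from lower to higher index, and $m_a,m_b$ are their reduced masses. We put $\alpha=\arg a$, $\theta=\arg b$ and $G=m_a\,a\wedge\dot a$.
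\end{itemize}

\section{Proof of Theorem \ref{thm1}}\label{sec2}

Our solutions will be zeros of finite systems of equations which we control only in the $C^0$ sense, so we begin with some degree theory.

A \emph{system} is a bounded open set $D\subset\rr^d$ with an ordered list of real equations $f_1=\dots=f_d=0$. The function $f_i$ need only be defined and continuous on
$$Z_{i-1}=\{x\in\overline D: f_1=\dots=f_{i-1}=0\}.$$
The system is \emph{essential} if $Z_d\subset D$ and a continuous extension of $(f_i)$ to $\overline D$ has nonzero Brouwer degree. The straight homotopy between two extensions has constant zero set, so the choice of extension does not matter. We may always shrink $D$ to a neighborhood of $Z_d$.

We say that systems $(f_i^\nu)$ on $D$ \emph{converge} to $(f_i)$ if the following holds for each $i$. Whenever points $x_\nu\in Z^\nu_{i-1}$ tend along a subsequence to $x\in Z_{i-1}$ with $f_i(x)\ne0$, the number $f_i^\nu(x_\nu)$ eventually has the sign of $f_i(x)$. In particular we may multiply the equations by positive factors before taking a limit.

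\begin{lm}\label{deg}
If systems $(f_i^\nu)$ converge to an essential system, then they are essential for large $\nu$, and their zeros approach its zeros.
\end{lm}

\begin{proof}
By induction on $i$, limits of points of $Z_i^\nu$ lie in $Z_i$. Extend all the functions, fix a small $\delta>0$, and put
$$g_i^\nu=\operatorname{sign}(f_i)\max(|f_i|-\delta,0)+\delta\arctan f_i^\nu .$$
Then $g^\nu$ is uniformly close to $f$, so it has the same degree. By compactness, for large $\nu$ the functions $g_i^\nu$ and $f_i^\nu$ have the same signs and zeros on $Z^\nu_{i-1}$. Hence the straight homotopy from $g^\nu$ to $f^\nu$ has the constant zero set $Z_d^\nu\subset D$.
\end{proof}

An \emph{event datum} is a tuple $(Y,e^\pm,\theta^\pm)$. Here $Y$ is the state of the $n-1$ bodies obtained by merging the colliding pair, and $e^\pm,\theta^\pm$ are the limiting Kepler energies and directions of that pair. By Levi-Civita regularization, the datum determines the solutions before and after the event, and they depend analytically on it.

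Fix times $s_k\in(t_k,t_{k+1})$. A \emph{broken chain} is a periodic sequence of event data whose solutions reach the adjacent times $s_k$ without further collision. It has two states at $s_k$: the state $X_k^-$ coming from $t_k$, and the state $X_k^+$ coming from $t_{k+1}$.

\begin{dfn}\label{robust}
A scheme \textbf{robustly carries} the braids $(\beta_k)$ with tolerance $\eta$ if there are times $s_k$, an index $k_0$, and an essential system with blocks of equations $(E,F_0,\dots,F_{L-1})$, such that the following hold.
\begin{enumerate}
\item[(i)] Each point of $\{E=0\}$ determines a broken chain, in a continuous way.
\item[(ii)] $F_k=\Phi_k(X_k^-,X_k^+)$, where $\Phi_k$ is continuous on an open set of pairs of states. For $k\neq k_0$, $\Phi_k$ vanishes only if the two states are equal. For $k=k_0$ this holds provided the two states have the same angular momentum.
\item[(iii)] The chain given by any zero is $\eta$-aligned and has the braids $\beta_k$.
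\end{enumerate}
\end{dfn}

A zero does give a chain, because angular momentum is conserved along arcs and across events. We will prove Theorem \ref{thm1}(a) in the stronger form that the scheme robustly carries $(\beta_k)$.

The induction starts from three bodies on the real axis, with $x_1\le x_2\le x_3$. Along such a solution a Jacobi field splits into a real and an imaginary part. Since $U$ is strictly convex there, a nonzero real Jacobi field $\xi$ satisfies
\begin{equation}\label{convex}
\frac{d}{dt}\langle\xi,\dot\xi\rangle=|\dot\xi|^2+D^2U(\xi,\xi)>0 .
\end{equation}
If $\xi$ comes from varying an event datum at $t=0$, then $\delta a=O(|t|^{4/3})$, so $\langle\xi,\dot\xi\rangle=m_b\,\delta b\,\delta\dot b$ at the event.

For an imaginary Jacobi field we denote the variations of $\alpha,\theta,G,\mu$ by the same letters. They satisfy
\begin{equation}\label{trans}
\dot\alpha=\frac{G}{m_aa^2},\qquad \dot\theta=\frac{\mu-G}{m_bb^2},\qquad \dot G=-\kappa(\alpha-\theta).
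\end{equation}
For the pair $(1,2)$ we have $\kappa=m_am_3ab\,(|x_3-x_2|^{-3}-|x_3-x_1|^{-3})$. Thus $\kappa\asymp a^2/b^3$ while the remaining body keeps away from the pair. The fields that come from varying an event datum are those with $G=0$ at the event.

\begin{lm}\label{base}
Divide $\rr/T\zz$ into an even number of intervals, called left and right alternately. Let $\mathcal M$ be a finite set of mass triples with sum $M$. Attach a triple in $\mathcal M$ to each division point, so that $m_3$ agrees at the two ends of a left interval and $m_1$ agrees at the two ends of a right interval. Then there are intervals $J_i$, arbitrarily close to the division points, and $T_0>0$ with the following property.

Consider any scheme with masses in $\mathcal M$ in which each $J_i$ is an arc with the attached masses and all other arcs are shorter than $T_0$. Suppose that $q_k=1$ in the closed left gaps between the $J_i$, and $q_k=2$ in the right ones. Then the scheme robustly carries the trivial braids, with any tolerance.
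\end{lm}

\begin{proof}
\emph{Step 1: switching arcs.} Let $b,b'$ be the outer Jacobi coordinates of the pairs $(1,2)$ and $(2,3)$. A \emph{switching arc} is a real solution, collision-free on $(0,S)$, which starts at a collision of $1,2$ with $b(0)=b_0$ and ends at a collision of $2,3$ with $b'(S)=b_1$.

For any $b_0,b_1,S>0$ we obtain one by minimizing the action among paths with $x_1\le x_2\le x_3$. Indeed, compare a minimizer $x$ with $x+s\varphi y$, where $y_1<y_2<y_3$ and $\varphi\ge0$ has compact support. Letting $s\downarrow0$ gives $\int\varphi\,(x_l-x_j)^{-2}dt<\infty$ by monotone convergence. An $H^1$ function vanishing at $t_*$ is $O(|t-t_*|^{1/2})$, so there is no interior collision. By \eqref{convex}, and its analogue for the difference of two solutions, the switching arc is unique and depends analytically on $(b_0,b_1,S)\in\rr_+^3$.

Consider the imaginary Jacobi fields for which the colliding pair has $G=0$ at each end. Call the arc \emph{nondegenerate} if those with $\mu=0$ are rigid rotations. This is the nonvanishing of an analytic determinant. In that case $\theta'(S)-\theta(0)=\varkappa\mu$ for a constant $\varkappa$, where $\theta'=\arg b'$, and we put
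$$f=\varkappa-\frac{\dot b(0)}{Mm_b}+\frac{\dot b'(S)}{Mm_{b'}} .$$

We claim that neither the determinant nor $f$ vanishes identically. Let $S\to0$ with $b_0,b_1$ fixed, and rescale time to $[0,1]$. The force is multiplied by $S^2$, so the minimizer tends to the straight segment, in $H^1$ and in $C^1_{\rm loc}(0,1)$. On $(0,1/2]$ we have $\ddot a\le CS^2$, hence $a$ is increasing there. Then \eqref{trans} gives $|G|\le CS^2a^2\sup|\alpha-\theta|$, so $\alpha$ becomes constant in the limit. The same holds at the other end.

Thus the normalized fields tend to affine functions $y(t)$ with $y(0)=\theta(0)x(0)$ and $y(1)=\theta'(1)x(1)$. Their angular momentum is $(\theta'(1)-\theta(0))\langle x(0),x(1)\rangle$, and $\langle x(0),x(1)\rangle>0$. So the arc is nondegenerate and $\varkappa=O(S)$. Consequently $Sf$ tends to a nonzero linear function of $x(1)-x(0)$, a vector which ranges over an open cone. This proves the claim.

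Next let $\mathcal E_0=\dot b(0)^2/2-M/b_0$ and $\mathcal E_1=\dot b'(S)^2/2-M/b_1$. For $S=1$, minimize the action minus
$$2\sqrt{2M}\,\big(m_b\sqrt{b_0}+m_{b'}\sqrt{b_1}\big)$$
with $b_0,b_1\ge0$ free. This functional is coercive. At a minimizer $b_0>0$: otherwise, moving the third body outward by $s(1-t)$ costs $O(s)$ and gains a multiple of $\sqrt s$. Likewise $b_1>0$.

The natural boundary conditions say that $\mathcal E_0=\mathcal E_1=0$ and $\dot b(0)<0<\dot b'(1)$. A real Jacobi field with $\delta\mathcal E_0=\delta\mathcal E_1=0$ then has $\langle\xi,\dot\xi\rangle\ge0$ at the start and $\le0$ at the end, so it vanishes by \eqref{convex}. Hence $(\mathcal E_0,\mathcal E_1)$ are local coordinates on the arcs with $S=1$. By scaling,
\begin{equation}\label{fhat}
f=S^{-1/3}\hat f(S^{2/3}\mathcal E_0,S^{2/3}\mathcal E_1),
\end{equation}
where $\hat f$ is a quotient of two nonzero analytic germs at the origin.

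\emph{Step 2: joining the arcs.} For each of the given intervals choose a negative energy whose Kepler period, for the mass $M$, is close to the length of the interval. At each division point take the switching arc, or its time reversal, with the two adjacent energies and a small duration $S_i$. For generic energies, \eqref{fhat} is a nonzero Laurent series in odd powers of $S_i^{1/3}$. We can therefore choose the $S_i$ so that all the arcs are nondegenerate and $\sum f_i\ne0$.

Join consecutive arcs by the radial Kepler motion $\ddot b=-M/b^2$, with the pair merged. Rescale slightly so that the period is $T$. This defines the intervals $J_i$. Integrating $\ddot b=-M/b^2$ over the gaps gives
\begin{equation}\label{twist}
\sum_i\varkappa_i+\int_{\rm gaps}\frac{dt}{m_bb^2}=\sum_if_i\ne0 .
\end{equation}
Now keep the $J_i$ fixed and regard the values $b_0,b_1$ of all the switching arcs as unknowns. Require that the Kepler motion issuing from each arc arrives with the value of $(b,\dot b)$ at which the next arc starts. By \eqref{convex}, which also holds on the gaps, we have a nondegenerate solution of these equations.

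\emph{Step 3: opening the pair.} Given $(b,\dot b)$ at an event and a small $\tau$, there is a pair energy, depending continuously on $(b,\dot b)$, for which the next collision occurs after time $\tau$. This follows from the implicit function theorem, since after scaling the regularized motion of $a$ is a small perturbation of the Kepler problem. On this arc $a$ is concave and $a=O(\tau^{2/3})$.

Filling the gaps with such arcs gives $\ddot b=-M/b^2+O(T_0^{4/3})$. So for small $T_0$ the solution of Step 2 persists, and the scheme has a real chain.

Consider a periodic Jacobi field of this chain. Its real part vanishes by \eqref{convex}. For the imaginary part, on a short arc we have $\int\kappa(\alpha-\theta)dt=0$, so $\alpha-\theta$ has a zero. Since $a$ first increases and then decreases, $|G|\le C\tau a^2\sup|\alpha-\theta|$. By \eqref{trans} it follows that $\sup|\alpha-\theta|\le C\tau|\mu|$ and $|G|\le C\tau^2|\mu|$.

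The total change of $\theta$ over a period is therefore $\mu(\sum f_i+o(1))$ as $T_0\to0$. By \eqref{twist} we get $\mu=0$, and then the field is a rigid rotation.

Finally take the event data as unknowns, with one collision direction fixed at $0$. Let $\Phi_k$ be the difference of the two states. At $k_0$, take this difference in a chart having $\mu$ as one coordinate, and omit that coordinate. We have shown that the chain is a nondegenerate zero, so Definition \ref{robust} holds on a small neighborhood of it.
\end{proof}

We now describe how a body leaves a tight binary. Consider a triple whose pair has size $O(\ep)$. After magnifying lengths by $\ep^{-1}$ and times by $\ep^{-3/2}$, let $h$, $G$ and $g$ be the energy, the angular momentum and the direction of the apocenter of the pair's osculating ellipse. We assume that $h$ lies in a compact subset of $(-\infty,0)$ and that the eccentricity is bounded away from zero. Collisions of the pair are regularized. Other bodies may be present, at distances from the triple that are bounded below.

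The Kepler equations for $a$ and $b$ are then perturbed by $O(|a||b|^{-3})$ and $O(\ep^2|b|^{-4}+|b|)$ respectively. Put $\chi=|b||\dot b|^2/(2M)-1$. Suppose that a solution crosses $|b|=R\ep$ outward, with $b\wedge\dot b=O(\sqrt\ep)$. In the region
\begin{equation}\label{region}
R\ep\le|b|\le\delta,\qquad|\chi|\le1/2,
\end{equation}
the derivatives with respect to $\log|b|$ satisfy
\begin{equation}\label{neck}
\begin{aligned}
\chi'&=\chi+O(\ep^2|b|^{-2}+|b|^3), & (b\wedge\dot b)'&=O(\ep^2|b|^{-3/2}+|b|^{7/2}),\\
\theta'&=O(\ep^{1/2}|b|^{-1/2}+|b|^3), & (h,G,g)'&=O(\ep^{3/2}|b|^{-3/2}).
\end{aligned}
\end{equation}
Indeed, these estimates hold as long as $d|b|/dt\asymp|b|^{-1/2}$. For large $R$ and small $\delta$, their integrals show that this condition and the assumptions on the pair persist. The solution can leave \eqref{region} only transversally, so the value $\chi_{\rm ex}$ of $\chi$ at the exit depends continuously on the initial data.

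For an isolated triple take $\ep=1$ and $\delta=\infty$; the terms with positive powers of $|b|$ are then absent. We call the solution \emph{hyperbolic} if it exits through $\chi=1/2$, \emph{elliptic} if it exits through $\chi=-1/2$, and \emph{parabolic} if it never exits. The first two conditions are open. So there is a continuous function $\Pi$, for instance a signed distance, which is respectively positive, negative and zero in the three cases.

Along parabolic solutions $h$ tends to the total energy, and $\theta$ and $(G,g-\theta)$ have limits $\theta_\infty$ and $w$, which depend continuously on the solution. Superscripts $\pm$ will refer to the future and the past.

The next definition records how binaries are to be inserted into a chain of $n$ bodies. The arcs of that chain will be called \emph{flights}; event $k$ lies between flights $k-1$ and $k$.

\begin{dfn}
An \textbf{itinerary} is a periodic sequence, with at least two flights per period, of the following data. Flight $k$ has masses $\hat m^k\in\rr_+^{n+1}$, a pair $(p_k,p_k+1)$, a sign $d_k$, and a label ``shallow'' or ``deep''. Event $k$ has a triple $(q_k,q_k+1,q_k+2)$, a sign $\varsigma_k$ and an integer $j_k$. We require:
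\begin{enumerate}
\item[(i)] $p_{k-1},p_k\in\{q_k,q_k+1\}$. In both $\hat m^{k-1}$ and $\hat m^k$, the middle mass of the triple is at most the larger of the outer two.
\item[(ii)] If flights $k-1$ and $k$ have the same label, then $\hat m^k$ is obtained from $\hat m^{k-1}$ by reversing the triple $j_k$ times. Such an event is called \textbf{ordinary}.
\item[(iii)] Otherwise $p_{k-1}=p_k=q_k=1$ and $j_k=0$, and the two mass vectors have the same sum and differ at most in the first two entries. Such an event is called \textbf{special}. No two consecutive events are special.
\end{enumerate}
Given times $t_k$, merging each pair into one body yields a scheme of $n$ bodies, the \textbf{coarse scheme}.
\end{dfn}

Ordinary events will become collision-free encounters. Special events will survive as the events of a chain of $n+1$ bodies.

\begin{prop}\label{enc}
Given an itinerary and $\eta>0$, there are $\Lambda>1$, an integer $K$, and an essential system of the following form. Put $\bar h_k=-1$ for shallow flights and $\bar h_k=-\Lambda$ for deep ones.

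The system begins with a block $E'$. Each point of $\{E'=0\}$ determines continuously, for each event $k$, an initial datum for its triple. This is a collision-free state if the event is ordinary, and an event datum if it is special. The resulting three-body motion has energy $\bar h_{k-1}$ in the past and $\bar h_k$ in the future. It reaches \eqref{region} in both time directions, with the pairs of flights $k-1$ and $k$ respectively. The remaining equations are
\begin{equation}\label{enceq}
\Pi_k^\pm=0,\qquad \Theta_k=\pi(2\varsigma_kK+j_k),\qquad w_k^+=w_{k+1}^- ,
\end{equation}
where $\Theta_k$ is the total rotation of $b$. At every zero, the $k$-th motion has these properties.
\begin{enumerate}
\item[(i)] It has no collision other than its event, if it has one. The first component of $w_k^+$ is nonzero and has the sign $d_k$.
\item[(ii)] There is a middle interval of time in which the directions of $z_2-z_1$ and $z_3-z_2$ differ by less than $\eta$. Before and after it, the two vectors between the members of the pair and the remaining body, oriented like $b$, have directions within $\eta$ of $\theta_\infty^-$ and $\theta_\infty^+$ respectively.
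\item[(iii)] A special event occurs at the end of the middle interval that faces the deep flight. Its collision directions are within $\eta$ of the direction of $b$.
\end{enumerate}
\end{prop}

In $\Theta_k$ we pass from the incoming vector $b$ to the outgoing one during the middle interval, keeping the numbering of the bodies. If $j_k$ is odd, the triple is then renumbered in reverse. This changes the signs of $a$ and $b$, and does not affect $w$. The proposition is proved in the Appendix. We use it now for the inductive step.

Let $\Omega_k(h)$, a constant multiple of $|h|^{3/2}$, be the mean motion of the pair of flight $k$ at energy $h$.

\begin{prop}\label{res}
Given an itinerary and $\eta$, there are $K$, $\Lambda$ and $\eta'>0$ with the following property. Suppose that the coarse scheme with times $t_k$ robustly carries $(\beta_k)$ with tolerance $\eta'$. Let $l_k=l_k(\ep)$ be integers such that
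\begin{equation}\label{lk}
2\pi\ep^{3/2}l_k\to d_k\,\Omega_k(\bar h_k)(t_{k+1}-t_k)\quad\text{as }\ep\to0,
\end{equation}
and consider the cyclic word
\begin{equation}\label{word}
\prod_k\Delta_{q_k}^{2\varsigma_kK+j_k}\,c_{p_k}(\beta_k)\,\sigma_{p_k}^{2l_k}.
\end{equation}
Then the following hold for small $\ep$.
\begin{enumerate}
\item[(a)] Suppose there are special events. Cut \eqref{word} on the deep side of each of their $\Delta$-factors, and assume that the pieces are pure. Then the scheme of $n+1$ bodies formed by the special events robustly carries these pieces with tolerance $\eta$.
\item[(b)] Suppose there are none, and that \eqref{word} is pure. Then it is realized by a collision-free $T$-periodic solution. At each time $s_k$ this solution has one mutual distance $O(\ep)$, while the others are bounded below.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{enc} with $\eta/10$, and shrink the domain of its system to a small neighborhood of the zeros. Take $R$ so large that, by \eqref{neck}, $G$ cannot vanish in \eqref{region}. Extend $\Theta_k$, $w_k^\pm$ and $\theta_\infty^-$ continuously from parabolic motions to nearby data. Choose $\eta'<\eta/10$ so small that no zero reaches the boundary when the last two equations in \eqref{enceq} are perturbed by at most $3\eta'$. We treat case (a) first.

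\emph{Step 1: the unknowns.} We take the unknowns of the coarse system and those of Proposition \ref{enc}, and impose $E=E'=0$. For each event we add a time $\tau_k$ near $t_k$, and energies $h_k^-$ near $\bar h_{k-1}$ and $h_k^+$ near $\bar h_k$. We set $h_k^-=h_k^+$ at ordinary events and $\tau_k=t_k$ at special ones. So there are two new unknowns per event.

Let $(Y_k,e_k^\pm,\theta_k^\pm)$ be the coarse event datum. Modify the three-body datum so that its energies are $h_k^\pm$, by scaling it or by changing the pair energies at its event. Rotate it so that $\theta_\infty^-=\theta_k^-$. Shrink it by the factor $\ep$, and put it in place of the merged body of $Y_k$ at time $\tau_k$. This is an initial datum for $n+1$ bodies. In magnified units the other bodies perturb the triple by $O(\ep^3)$, so up to $|b|=R\ep$ the motion converges to the three-body motion.

\emph{Step 2: the equations.} Let $\bar\chi_k^\pm$ be the value of $\chi$ on the coarse solution when its colliding bodies are at distance $\delta$. For small $\delta$ we have $|\bar\chi_k^\pm|<1/4$. Moreover, for fixed $Y_k$ and $\theta_k^\pm$, this value determines $e_k^\pm$ among the solutions with $|\chi|\le1/2$ up to distance $\delta$. Indeed, after scaling by $\delta$ the regularized equations are $C^1$-close to those of the Kepler problem, where $\chi$ is proportional to the energy. We impose
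\begin{equation}\label{eq1}
\chi_{\rm ex}^\pm=\bar\chi_k^\pm,\qquad \Theta_k=\pi(2\varsigma_kK+j_k)+\theta_k^+-\theta_k^- .
\end{equation}
If the three-body motion is hyperbolic or elliptic, then $\chi_{\rm ex}=1/2$ or $-1/2$ for small $\ep$. So the first equations converge to $\Pi_k^\pm=0$.

Consider solutions of \eqref{eq1} with $\ep\to0$ and convergent parameters. They leave \eqref{region} through $|b|=\delta$. Replace the pair by its center of mass. By \eqref{neck}, a subsequence then converges to a motion of $n$ bodies with a binary collision at $\tau_k$. That motion has the data $Y_k$ and $\theta_k^\pm$, and the values $\bar\chi_k^\pm$, so it is the coarse solution.

Beyond $|b|=\delta$ the elements $(h,G,g)$ change only by $O(\ep^{3/2})$. Hence at the adjacent times $s_{k-1}$ and $s_k$,
$$h\to h_k^\pm,\qquad (G,g)\to w_k^\pm+(0,\theta_k^\pm).$$
The pair has no collision apart from a special event. So we can follow $\alpha$ continuously, starting near $0$ at the end of the middle interval. Up to a bounded error, $|\alpha|$ is the elapsed mean anomaly, whose rate is $\ep^{-3/2}(\Omega_k(h)+O(\ep^3|b|^{-3}+\ep^3))$ on flight $k$.

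At $s_k$ we now have two states, and we write $[\,\cdot\,]_k$ for the value at the first minus the value at the second. We impose
\begin{equation}\label{eq2}
\Phi_k=0,\qquad [h]_k=[G]_k=[g]_k=0,\qquad[\alpha]_k=2\pi l_k,
\end{equation}
where $\Phi_k$ is evaluated with the pair replaced by its center of mass. By the preceding paragraphs and \eqref{lk}, these equations converge, up to sign, to
\begin{gather}
F_k=0,\qquad w_k^++(0,\theta_k^+)=w_{k+1}^-+(0,\theta^-_{k+1}),\label{lim1}\\
\begin{gathered}
h_k^+=h_{k+1}^-,\\
\Omega_k(h_k^+)(s_k-\tau_k)+\Omega_k(h_{k+1}^-)(\tau_{k+1}-s_k)=\Omega_k(\bar h_k)(t_{k+1}-t_k).
\end{gathered}\label{lim2}
\end{gather}
Here $F_k$ is computed with the events at the times $\tau_k$.

\emph{Step 3: the degree.} Equations \eqref{lim2} involve only the new unknowns. Between two consecutive special events they force all the energies to be equal. Since the end times are fixed, the common energy is $\bar h_k$, and then $\tau_k=t_k$. The same argument applies to the linearized equations, so this zero is nondegenerate.

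In all the other equations we may therefore move the new unknowns to these values by a homotopy, without changing the zero set. At a zero $|\theta_k^\pm|<\eta'$. So a second homotopy removes the terms $\theta_k^\pm$ from \eqref{eq1} and \eqref{lim1} without creating zeros on the boundary. What remains is the product of \eqref{lim2}, the coarse system and the system of Proposition \ref{enc}. Hence the limit system is essential. By Lemma \ref{deg}, so is our system for small $\ep$.

\emph{Step 4: conclusion.} Since $G\ne0$, the quantities $(h,G,g,\alpha\bmod2\pi)$ determine the state of the pair. So for $k\neq k_0$, equations \eqref{eq2} imply that the two states at $s_k$ agree. For $k=k_0$ they imply this when the total angular momenta agree.

On each arc of the new scheme retain one of the times $s_k$, and include $s_{k_0}$ among those retained. Put all equations other than \eqref{eq2} at the retained times into the first block. Near the zero set, $[\alpha]_k-2\pi l_k$ is the principal value of the difference of two angles, and so it is a function of the two states. After shrinking the domain, we have (i) and (ii) of Definition \ref{robust}. The chains obtained are $\eta$-aligned, by Proposition \ref{enc}(ii), (iii) and the alignment of the coarse chain.

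During its middle interval, triple $k$ is tiny and nearly collinear, and it turns from one nearly horizontal position to another. By \eqref{eq1} it contributes the $k$-th $\Delta$-factor of \eqref{word}. Between middle intervals the pair can be shrunk toward its center of mass without meeting any other body. It makes $l_k$ turns while the $n$ centers trace $\beta_k$, which gives $c_{p_k}(\beta_k)\sigma_{p_k}^{2l_k}$. This proves (a).

In case (b), fix $\tau_{k_0}=t_{k_0}$ and omit the equation $[h]_{k_0}=0$. The other energy equations still make all the energies equal, so Step 3 is unchanged. At a zero, conservation of angular momentum shows that the two states at $s_{k_0}$ can differ only in $h$. With the other coordinates fixed, the total energy is $h/\ep$ plus a function whose $h$-derivative is $O(\ep^2)$. Conservation of energy thus gives $[h]_{k_0}=0$, and the solution is periodic.
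\end{proof}

It remains to choose itineraries for which the large exponents in \eqref{word} cancel. We use two rules.

\emph{Cancelling $K$.} Suppose that a string of consecutive $\Delta$-factors has a common index $q$, and that there is no cut and no flight with $\beta_k\ne1$ between them. Then $\Delta_q^2$ commutes with everything in the string. If the number of factors is even, we choose the signs $\varsigma_k$ alternately, and $K$ disappears from the string.

\emph{Prescribing the turns of a pair.} A \emph{run} is a string of consecutive flights with a common index $p$, separated by ordinary events with $j_k=0$. On a run, $\Omega_k(\bar h_k)$ is constant. We call the run \emph{balanced} if $\sum d_k(t_{k+1}-t_k)=0$. In that case \eqref{lk} allows us to make $\sum l_k$ equal to any prescribed integer $l$. Since $\sigma_p^2$ commutes with the other factors of the run, its powers combine to $\sigma_p^{2l}$.

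\begin{proof}[Proof of Theorem \ref{thm1}]
We prove the robust form of (a), together with (b), by induction. In (a), label the arcs of the given scheme shallow and deep alternately; its events will be the special events. In (b), regard the whole time circle as one shallow arc. On a given arc, denote the masses by $A\ge B\ge C\ge D\ge\cdots$.

\emph{Case 1: four bodies.} In terms of the standard generators $A_{ij}$ of $P_4$,
$$\sigma_p^2=A_{p,p+1},\quad\Delta_1^2=A_{12}A_{13}A_{23},\quad\Delta_2^2=A_{23}A_{24}A_{34},\quad\Delta_2\sigma_1^2\Delta_2^{-1}=A_{14}.$$
Write each prescribed braid as a product of these elements and their inverses. It becomes a word in letters $\sigma_p^{\pm2}$ and $\Delta_q^j$. Between letters the masses are in the order $(A,B,C,D)$ or $(A,D,C,B)$. In both orders every consecutive triple satisfies the mass condition of an itinerary.

Divide the time circle into left and right intervals, so that every special event is interior to a left interval and every letter has an interval of its own. Use left intervals for $\sigma_1,\sigma_2,\Delta_1$ and right intervals for $\sigma_3,\Delta_2$. For a letter $\Delta_q^j$ insert an ordinary event with $j_k=j$. Put $p=1$ on a subinterval around each special event and on a subinterval for each letter $\sigma_1^{\pm2}$. Put $p=3$ on a subinterval for each letter $\sigma_3^{\pm2}$, and $p=2$ elsewhere.

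These events and the endpoints of these subintervals cut the circle into pieces, which will be our runs. (If there are no such times, insert one event.) Choose the times so that no piece has a division point as its midpoint.

Apply Lemma \ref{base} to the coarse masses, with the $J_i$ avoiding all these times and midpoints. Insert events with $j_k=0$ at the changes of $p$, at the midpoints and at the ends of the $J_i$. Insert enough further ones that all other flights are shorter than $T_0$. Take $q_k=1$ in left gaps and $q_k=2$ in right gaps. By adding events we can also arrange that each gap, or each part into which a cut divides it, contains an even number of $\Delta$-factors.

Then $K$ cancels. Balance each run by changing the sign $d_k$ at its midpoint, and prescribe its turns according to the letters it contains. Now \eqref{word} reduces to the required braids, and Proposition \ref{res} finishes this case.

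\emph{Case 2: from $n\ge4$ bodies to $n+1$.} Let $\Gamma_p=c_p(P_n)\langle\sigma_p^2\rangle$. The group $P_{n+1}$ is generated by the full twists $T_{ij}$ of the strands $i,\dots,j$, because $T_{ij}=T_{i,j-1}A_{ij}\cdots A_{j-1,j}$. We have $T_{2j}\in\Gamma_2$, and $T_{ij}\in\Gamma_1$ for $i\ne2$. Moreover $\Gamma_2=\Delta_1\Gamma_1\Delta_1^{-1}$, since $\Delta_1$ carries the strands $2,3$ together to the positions $1,2$.

On an arc with $A\ge B+C$, write the prescribed braid as a product of elements of $\Gamma_1$ and $\Gamma_2$. On an arc with $A<B+C$, use $\Gamma_1$ and $\Delta_1\Gamma_1\Delta_1^{-1}$. Begin and end each product with $1\in\Gamma_1$.

Represent an element $c_p(\beta)\sigma_p^{2l}$ by a run of two flights of equal duration and opposite signs, carrying the braids $\beta$ and $1$. Represent $\Delta_1^{\pm1}$ by an event with $j_k=\pm1$, cancelling adjacent inverse letters. Take every $q_k=1$. By splitting trivial flights in two, we make the number of $\Delta$-factors between any two successive cuts or nontrivial flights even. (If there are none, we make the total number even.) Then $K$ cancels, and \eqref{word} reduces to the required braids.

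Every triple has the masses $(A,B,C)$ or $(C,B,A)$, so this is an itinerary. The coarse masses are
$$(A+B,C,D,\dots),\qquad (A,B+C,D,\dots)\qquad\text{or}\qquad(C+B,A,D,\dots).$$
The second occurs only if $A\ge B+C$, and the third only if $A<B+C$, so they are non-increasing. The number of events is even. By induction the coarse scheme robustly carries its braids with tolerance $\eta'$, and Proposition \ref{res} completes the proof.
\end{proof}

\section{Braids with prescribed energy and angular momentum}\label{sec3}

A solution is \emph{relatively periodic} if $z(t+T)=e^{i\varphi}z(t)$ for some $\varphi$. It defines a free homotopy class in the space of collision-free configurations modulo rotations. This is the setting of \cite{MM15}, where the cases of zero and of large angular momentum were left open for three bodies. With four or more bodies no restriction is needed.

\begin{thm}\label{thm2}
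Let $N\ge4$. For any positive masses, any $H_0<0$ and any $\mu_0\in\rr$, every free homotopy class modulo rotations is realized by infinitely many collision-free relatively periodic solutions with energy $H_0$ and angular momentum $\mu_0$.
\end{thm}

\begin{proof}
Every such class is represented by a pure braid. We repeat Section \ref{sec2} with one more unknown and one more equation.

In Definition \ref{robust}, add a continuous real function $\varphi$ on $\{E=0\}$, replace $X^+_{k_0}$ by $e^{i\varphi}X^+_{k_0}$, and append the equation $\mu(X^-_{k_0})=0$. Require $|\varphi|<\eta$ at the zeros. The braid of the arc $k_0$ is read after rotating its end back through $\varphi$.

In Lemma \ref{base}, take $\varphi$ as a new unknown. The real chain, with $\varphi=0$, is still a nondegenerate zero. Indeed, a Jacobi field with $\mu=0$ is a single rigid rotation along all the arcs, so its $\varphi$-component vanishes.

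In Proposition \ref{res}, use the function $\varphi$ of the coarse system. It adds a term smaller than $\eta'$ to the second equation of \eqref{lim1} at $k_0$, which our choice of $\eta'$ permits. The angular momentum of the pair is $O(\sqrt\ep)$, so the new equation $\mu=0$ converges to the coarse one. Rotations preserve $\mu$ and $H$, so Step 4 is unchanged.

At the last step of the induction, replace $\mu=0$ by
$$\mu-\mu_0|H_0|^{1/2}|H|^{-1/2}=0 .$$
Since $H\asymp-1/\ep$, this equation has the same limit. We obtain relatively periodic solutions in the given class with $\mu|H|^{1/2}=\mu_0|H_0|^{1/2}$. This quantity is invariant under scaling, so scaling them to energy $H_0$ gives angular momentum $\mu_0$. Letting $\ep\to0$ gives infinitely many.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{enc}. The encounters will consist of many passages near an Euler triple collision, joined to infinity by nearly collinear parabolic motions.

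Fix three masses with $m_2\le\max(m_1,m_3)$. Let $c$ be the real Euler configuration of norm one with $c_1<c_2<c_3$, and let $c'$ be a real unit vector orthogonal to it. Write \eqref{newton} as $\ddot z=-A(z)z$. The eigenvalues of $A(c)$ on $c$ and $c'$ are $U(c)$ and $(1+\gamma)U(c)$. If the gaps of $c$ are proportional to $x$ and $1-x$, taking the trace gives the classical formula
$$\gamma=\frac{m_1(1+x^{-1}+x^{-2})+m_3\big(1+(1-x)^{-1}+(1-x)^{-2}\big)}{m_1+m_3+m_2\big(x^{-2}+(1-x)^{-2}\big)} .$$
By the central configuration equation for the first gap, the denominator is at most $(m_1+m_2)x^{-3}$. Suppose, by symmetry, that $m_2\le m_1$. If $x\ge1/2$, this bound gives $\gamma\ge7/16$. If $x\le1/2$, the denominator is at most twice the numerator. In either case $\gamma>1/8$, and we can put
$$\omega=\sqrt{2\gamma-1/4},\qquad\lambda=\tfrac12+i\omega,\qquad\ell(\ell+1)=6+4\gamma\quad(\ell>2).$$

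Use the coordinates $z=re^{i\vartheta}(c+uc')/\sqrt{1+|u|^2}$, with $u=u_1+iu_2$. Along a homographic solution $Z(t)c$, the linearized equation for the shape $u$ is
\begin{equation}\label{lin}
\ddot u+2(\dot Z/Z)\dot u=U(c)|Z|^{-3}\big((3+2\gamma)u_1-i\gamma u_2\big).
\end{equation}
Following McGehee \cite{Mc74}, consider on expanding solutions the variables
$$u,\qquad v=r^{3/2}\dot u,\qquad\nu=\mu r^{-1/2},\qquad Hr,$$
as functions of $\log\sqrt r$. They obey an analytic vector field near $0\in\rr^6$. Its linear part has the eigenvalue $-1$ on $\nu$ and $2$ on $Hr$. It has the eigenvalues $\ell,-\ell-1$ on $\Re(u,v)$, and $-\lambda,-\bar\lambda$ on $\Im(u,v)$.

Let $y$ be the complex eigencoordinate for $-\lambda$, normalized by $\Re y=u_2$. Complex conjugation of solutions changes the signs of $y$ and $\nu$. Hence
\begin{equation}\label{yeq}
y'=-\lambda y+B_1y+B_2\nu,\qquad\vartheta'=O(|y|+|\nu|),
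\end{equation}
where $B_1,B_2$ are real linear maps, analytic in the state and vanishing at the origin.

The stable manifold of the origin is a hypersurface in $\{H=0\}$. On it $y=O(r^{-1/4})$, the other variables are $O(r^{-1/2})$, and the limits
$$\zeta=\lim_{r\to\infty}r^{\lambda/2}y,\qquad\vartheta_\infty=\lim_{r\to\infty}\vartheta$$
exist. These statements hold uniformly on a complex neighborhood, so they hold together with derivatives in the initial data.

On a section $r=\text{const}$ of an energy level, the symplectic form is $d\mu\wedge d\vartheta+dp_u\wedge du$. Here $p_u/\sqrt r$ equals $v$ plus terms of higher order. Letting $r\to\infty$, we see that on the stable manifold the form is
\begin{equation}\label{symp}
d\mu\wedge d\vartheta_\infty+C_0\,d\zeta_1\wedge d\zeta_2,\qquad C_0\ne0 .
\end{equation}

The unstable manifold is two-dimensional. It consists of the collinear solutions issuing from triple collision, which we call \emph{ejection solutions}. Along one of them, the imaginary Jacobi fields with $\mu=0$, modulo rotation, are parametrized by their \emph{amplitude} $\zeta=\lim_{r\to0}r^{\lambda/2}y$. On these fields the symplectic form is again $C_0\,d\zeta_1\wedge d\zeta_2$. For contracting solutions we define $\zeta$ by reversing time, which changes the sign of $C_0$.

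\begin{lm}\label{zero}
Consider the section $\{H=0,\ \mu=1,\ \dot r=0\}$ modulo rotation, with coordinates $(u,v)$ near $0$. The solutions tending to the Euler shape in the past and those tending to it in the future form two transversal hypersurfaces. On their intersection $\zeta^-$ is a coordinate, and $\zeta^+=S(\zeta^-)$ with $S(0)=0$ and $\det DS=-1$. The map $\Sigma=DS(0)$ is not an isometry. Moreover
\begin{equation}\label{rot}
\vartheta_\infty^+-\vartheta_\infty^-=2\pi+C_1(|\zeta^-|^2+|\zeta^+|^2)+O(|\zeta^-|^3),\qquad C_1\neq0 .
\end{equation}
\end{lm}

\begin{proof}
The origin of the section is the parabolic homographic solution $Z=r_0(1+i\tau)^2$. Along it, \eqref{lin} becomes
\begin{equation}\label{tau}
\big((1+\tau^2)u_1'\big)'-4u_2'=\ell(\ell+1)u_1,\qquad\big((1+\tau^2)u_2'\big)'+4u_1'=-2\gamma u_2 .
\end{equation}
The tangent spaces of the two hypersurfaces consist of the solutions bounded at $-\infty$ and at $+\infty$ respectively. So the solutions bounded on $\rr$ form a space of dimension at least two. For such a solution, as $\tau\to\pm\infty$,
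$$u_1=O(|\tau|^{-3/2}),\qquad u_2=\Re(\zeta^\pm|\tau|^{-\lambda})+O(|\tau|^{-3/2}).$$
Here we have dropped a constant factor common to $\zeta^+$ and $\zeta^-$.

Take Fourier transforms, and put $f(k)=k(\hat u_1,i\hat u_2)$ for $k>0$. Then \eqref{tau} becomes
\begin{equation}\label{four}
f''=\begin{pmatrix}1+\ell(\ell+1)k^{-2}&4k^{-1}\\4k^{-1}&1-2\gamma k^{-2}\end{pmatrix}f .
\end{equation}
The function $u$ differs from its leading terms by an integrable function. Therefore $f=(0,A_+k^{\lambda}+A_-k^{\bar\lambda})+O(k)$ on $(0,\infty)$. With $q=e^{i\pi/4}e^{\pi\omega/2}$, the transforms of the leading terms give
$$|A_+|=\tfrac12|\Gamma(\lambda)|\,|q^{-1}\zeta^++q\zeta^-|,\qquad|A_-|=\tfrac12|\Gamma(\lambda)|\,|q\zeta^++q^{-1}\zeta^-| .$$

The matrix in \eqref{four} tends to the identity, so a polynomially bounded solution decays exponentially. The matrix is real and symmetric, so $\Im(f'\cdot\bar f)$ is constant, hence zero. Its limit at $k=0$ is $\omega(|A_+|^2-|A_-|^2)$. Thus $|A_+|=|A_-|$, that is,
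\begin{equation}\label{ident}
\sinh(\pi\omega)\,(|\zeta^+|^2-|\zeta^-|^2)=2\Im(\zeta^+\overline{\zeta^-}).
\end{equation}

If one of $\zeta^\pm$ vanishes, then both do, and $f=O(k)$. The exponents of \eqref{four} at $0$ are $\ell+1,-\ell,\lambda,\bar\lambda$. So $f$ is a multiple of the solution $\sum_{j\ge0} f_jk^{\ell+1+j}$, where $f_0=(1,0)$ and
$$\big[(\ell+j)(\ell+j+1)-\operatorname{diag}(\ell(\ell+1),-2\gamma)\big]f_j=4\begin{pmatrix}0&1\\1&0\end{pmatrix}f_{j-1}+f_{j-2}.$$
All the $f_j$ have nonnegative entries, so this solution does not decay. Hence $f=0$ and $u=0$. It follows that the bounded solutions form a plane, on which both $\zeta^-$ and $\zeta^+$ are coordinates. This proves transversality and defines $S$.

Now rotate and scale the solutions in the intersection. Comparing \eqref{symp} at the two ends, we find on this family
$$d\mu\wedge d(\vartheta_\infty^+-\vartheta_\infty^-)+C_0\sum_\pm d\zeta_1^\pm\wedge d\zeta_2^\pm=0 .$$
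At $\mu=1$ this gives $\det DS=-1$. If $\Sigma$ were an isometry, \eqref{ident} would make every vector an eigenvector of $\Sigma$, contradicting $\det\Sigma=-1$.

Scaling lengths by $s^2$ multiplies $\mu$ by $s$ and $\zeta^\pm$ by $s^\lambda$, and it fixes the angles. Contract the last identity with the generator of this action. At $\mu=1$ we get
$$d(\vartheta_\infty^+-\vartheta_\infty^-)=\frac{C_0}{2}\sum_\pm\Big(\omega\,d|\zeta^\pm|^2-\Im(\overline{\zeta^\pm}\,d\zeta^\pm)\Big).$$
Since $\det\Sigma=-1$, the two imaginary parts cancel up to $O(|\zeta^-|^2)$. This gives \eqref{rot} with $C_1=C_0\omega/2$.
\end{proof}

We pass to $H=-1$ and small $\mu>0$. A point $p=(u,v)$ near $0$ determines a solution with $\dot r=0$ and $r\asymp\mu^2$. After scaling to $\mu=1$, it is close to the corresponding solution of Lemma \ref{zero}.

Let $\xi$ be the eigencoordinate for $\ell$. Fix a small box around the origin of $\rr^6$, in which $|\xi|\le d$, $|Hr|\le r_1$ and the stable coordinates have norm at most $d$, with $r_1\ll d$. Our solution enters the box and leaves it transversally, through $|\xi|=d$ or through $r=r_1$. So the exit value $\xi^+_{\rm ex}(p,\mu)$ is continuous.

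The ejection solutions of energy $-1$ that stay in the box until $r=r_1$ are parametrized by their value $\xi\in(-d,d)$ there. The homothetic solution has $\xi=0$. Any given ejection solution of energy $-1$ is included if $r_1$ is small enough. Let $\Psi^\pm(p)$ be defining functions of the two hypersurfaces of Lemma \ref{zero}, positive on the side where $\xi$ becomes positive.

\begin{lm}\label{pass}
Let $\mu\to0$, $p\to p_*$ and $\xi\to\xi_*\in(-d,d)$.
\begin{enumerate}
\item[(a)] If $\Psi^+(p_*)\ne0$, then $\xi^+_{\rm ex}-\xi$ eventually has the sign of $\Psi^+(p_*)$.
\item[(b)] If $\xi^+_{\rm ex}=\xi$ along the sequence, then from $r=r_1$ on the solution converges to the ejection solution $\xi_*$, rotated by $\vartheta_\infty^+(p_*)$. Moreover $\mu^{-1/2}y$ differs by $o(1)$ from the Jacobi field with amplitude $\mu^{i\omega}\zeta^+(p_*)$.
\end{enumerate}
The same holds in backward time.
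\end{lm}

\begin{proof}
In (a) the limiting solution of zero energy leaves the box transversally through $\xi=\pm d$, and hence so do the nearby ones.

In (b) the time spent in the box tends to infinity, so the exit point approaches the unstable manifold. Since the origin is hyperbolic, the distance to it is at most
$$D(r)=C\big((\mu^2/r)^{s}+r^{s}\big)$$
for some $s>0$. By \eqref{yeq}, the function $\tilde y=\mu^{-\lambda}r^{\lambda/2}y$ satisfies $|\tilde y'|\le CD(r)(1+|\tilde y|)$. So $\tilde y$ is bounded, and both $\tilde y$ and $\vartheta$ vary by $O(Q^{-s})$ between $r=Q\mu^2$ and $r=1/Q$.

For large $Q$ and small $\mu$, at the first of these radii they are close to $\zeta^+(p_*)$ and $\vartheta_\infty^+(p_*)$. Beyond the second, $\nu=o(\mu^{1/2})$, so in the limit $\mu^{-1/2}y$ follows the linearized equation along the ejection solution. Let $\mu\to0$ and then $Q\to\infty$.
\end{proof}

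Next we connect triple collision to infinity. Choose one of the two adjacent pairs. An \emph{ordinary leg} is a parabolic ejection solution of energy $-1$ in which only this pair collides. A \emph{special leg} is defined in the same way, except that the first collision of the pair is an event. This event changes the two masses as prescribed and lowers the energy to $-\Lambda$.

\begin{lm}\label{legs}
There is an ordinary leg, and for all large $\Lambda$ there is a special leg, at which $\Pi$, as a function of $\xi$, has an isolated zero and changes sign.
\end{lm}

\begin{proof}
We use two results of McGehee on the collinear three-body problem with regularized binary collisions.
\begin{itemize}
\item At fixed negative energy, the parabolic solutions form a real analytic hypersurface \cite{Mc73}.
\item At zero energy and modulo scaling, $V=\sqrt r\,\dot r$ is a proper function which increases along every nonconstant orbit. The only rest points have $V^2=2U(c)$ \cite{Mc74}.
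\end{itemize}

Modulo scaling, the ejection solutions of negative energy form an analytic arc, whose endpoints are the two non-homothetic ejection solutions of zero energy. Take the endpoint whose shape moves toward the collision of our pair. Along it $2U(c)<V^2\le2U(z/r)$, so the shape never returns to $c$. Hence only our pair collides, $b\asymp r$, and $\ddot b\ge-C/b^2$.

Also $V\to\infty$, so $b/t^{2/3}\to\infty$. Since $\ddot b<0$, the velocity $\dot b$ decreases to a nonnegative limit. If the limit were zero, we would have $\dot b^2\le2C/b$ and $b=O(t^{2/3})$. So it is positive. Escape with positive limiting speed is an open condition, so the solutions on the arc near this endpoint are hyperbolic.

Call a solution \emph{returning} if $\dot b<0$ at some time before any collision involving the remaining body. This is an open condition. It holds for the homothetic solution and for every solution that has such a collision.

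By convexity $\ddot b\le-M/b^2$, so $\mathcal E=\dot b^2/2-M/b$ does not increase while $\dot b>0$. Thus elliptic solutions are returning. A solution that is not returning has $b\to\infty$ and, the energy being negative, a bounded pair; so it is hyperbolic or parabolic. By analyticity and connectedness, the parabolic parameters form a discrete subset of the arc. One of them separates returning from hyperbolic solutions, and it is the required ordinary leg.

For the special leg, evaluate $\mathcal E$ at the first time when either the pair collides or $\dot b=0$. This is a continuous function on the arc. It is negative at the homothetic solution and positive near the endpoint above. So there is a compact subarc on which $\dot b>0$ at the first collision, and at whose ends $\mathcal E$ has opposite signs.

After the event the pair has size $O(1/\Lambda)$, so $b$ is nearly Keplerian. For large $\Lambda$ the two ends are therefore returning and hyperbolic, and we conclude as before.
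\end{proof}

Fix such legs, and use their time reversals as incoming legs. For parabolic solutions near a leg, the vector $(G,g-\theta,\mu)$ changes sign under complex conjugation. So in \eqref{region} it satisfies, in Levi-Civita time, a linear differential equation. The coefficients depend continuously on the solution and are $O(|b|^{-2})$, hence uniformly integrable.

Consequently the Jacobi field of amplitude $\zeta$ along an ordinary leg has a limit $w=W\zeta$. In the situation of Lemma \ref{pass}(b), parabolic solutions converging to this leg satisfy
\begin{equation}\label{wlim}
\mu^{-1/2}w=W\big(\mu^{i\omega}\zeta^+(p_*)\big)+o(1).
\end{equation}
The corresponding approximation of $\mu^{-1/2}G$ is uniform along the whole leg. On these Jacobi fields the symplectic form is $dG\wedge d(g-\theta)$, so $|\det W|=|C_0|$.

Call $w$ \emph{good} if the corresponding Jacobi field has $G\ne0$ at every collision of the leg and at infinity. The good vectors form an open set, whose complement is a countable union of lines. If the right side of \eqref{wlim} tends to a good vector, then the solutions are eventually collision-free.

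On the deep part of a special leg we use the Jacobi field with $\mu=0$ and $(G,g-\theta)=(0,1)$ at the event. Denote its limit by $w_*$.

\begin{lm}\label{good}
For large $\Lambda$, this field has $G\ne0$ at all later collisions and at infinity. Moreover $w_*$ is good for any given incoming ordinary leg with the same pair, scaled to energy $-\Lambda$.
\end{lm}

\begin{proof}
Scale the energy to $-1$, and put $\phi=g-\theta$. The event then occurs at $b\asymp\Lambda$, so afterward $(G,\phi)$ stays within $o(1)$ of $(0,1)$.

On the osculating ellipse we have $a(\alpha-\theta)=a\phi+O(G)$. Suppose that $b$ is large and $|G/\phi|$ is small. Then by \eqref{trans} the change of $G$ between consecutive collisions has the sign of $-\phi$. Hence $G<0$ at all later collisions and at infinity.

Now follow the field with limit $w_*$ along the incoming leg. For the same reason, $G<0$ at all collisions that occur beyond a fixed large value of $b$. The finitely many other collisions exclude finitely many lines. As $\Lambda\to\infty$, $w_*$ tends to $(0,1)$ without lying on the line $G=0$, so it avoids all of them.
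\end{proof}

\begin{proof}[Proof of Proposition \ref{enc}]
Fix the legs required by the itinerary, and fix $\Lambda$ so large that Lemmas \ref{legs} and \ref{good} apply at all special events. Choose the boxes to include these legs.

We construct each encounter with $H=-1$ and $\mu>0$. Afterward we conjugate it if $\varsigma_k=-1$, and we scale it if both adjacent flights are deep. We absorb the effect of these operations on $w$ into the maps $W_k^\pm$. At a special event we use the masses of the shallow flight, and put the special leg on the deep side. We describe the case where this side is the future; the other case is symmetric.

\emph{Step 1: the return map.} A Jacobi field along the homothetic solution with amplitude $\zeta$ at ejection has some amplitude $\mathcal H\zeta$ at the final collision, and $\det\mathcal H=-1$. Put
$$P_\psi=e^{-i\psi}\mathcal He^{i\psi}S .$$
This is an analytic area-preserving map fixing $0$. By Lemma \ref{pass}, it relates successive passages when $\mu^{i\omega}=e^{i\psi}$.

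Write $\mathcal H\zeta=h_0\zeta+h_1\bar\zeta$ and $\Sigma\zeta=s_0\zeta+s_1\bar\zeta$. Then $|h_1|>|h_0|$, $|s_1|>|s_0|$, and
$$\operatorname{tr}DP_\psi(0)=2\Re\big(h_0s_0+h_1\bar s_1e^{-2i\psi}\big).$$
This trace has a simple zero. So there is an interval of $\psi$ on which the fixed point is elliptic, has no resonance of order at most four, and has a rotation angle $\rho(\psi)$ with $\rho'\ne0$. By the Birkhoff normal form \cite{SM71}, there is an area-preserving coordinate $\hat\zeta$, analytic in $\psi$, in which
\begin{equation}\label{bnf}
P_\psi(\hat\zeta)=\hat\zeta\,e^{i(\rho(\psi)+\rho_1(\psi)|\hat\zeta|^2)}+O(|\hat\zeta|^4).
\end{equation}

Start at $\hat\zeta=K^{-1/2}\varrho e^{i\phi^-}$, with $\varrho$ in a compact subset of $(0,\infty)$, and iterate $K+O(1)$ times. The modulus changes by $O(K^{-1})$, and the argument increases by $K\rho(\psi)+O(1)$. The sum of the angles \eqref{rot} along the orbit, less $2\pi$ for each passage, is
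\begin{equation}\label{sum}
C_2(\psi)\varrho^2+o(1),\qquad C_2(\psi)\ne0 .
\end{equation}
Indeed, the definite quadratic form in \eqref{rot} equals $C_2|\hat\zeta|^2+\Re(C_3\hat\zeta^2)$ up to cubic terms, with $C_2\ne0$. The cubic terms sum to $O(K^{-1/2})$. By \eqref{bnf}, $(e^{2i\rho}-1)\sum\hat\zeta^2$ telescopes to $O(K^{-1})$.

\emph{Step 2: crossing ellipses.} Let $O_\psi$ be the centered ellipse of area $\pi$ that is invariant under $DP_\psi(0)$. Put $O_\psi^-=e^{i\psi}O_\psi$ and $O^+_\psi=e^{i\psi}\Sigma O_\psi$, so that $\mathcal HO_\psi^+=O_\psi^-$.

These ellipses are not constant in $\psi$. Otherwise, by analyticity, $\Sigma(e^{-i\psi}O^-)=e^{-i\psi}O^+$ for all real $\psi$. Averaging the corresponding quadratic forms over $\psi$ would show that $\Sigma$ maps a circle to a circle, contrary to Lemma \ref{zero}.

For each event we choose $\psi_k$ in its interval, and an integer $i_k\equiv j_k\pmod 2$ with the sign of $C_2$. Define $\varrho_k>0$ by $C_2(\psi_k)\varrho_k^2=\pi i_k$, and let
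$$\mathcal C_k^\pm=\varrho_ke^{\psi_k/2\omega_k}\,W_k^\pm O^\pm_{\psi_k}.$$
The ellipses $\mathcal C_k^+$ and $\mathcal C_k^-$ have the same area, which is proportional to $|i_k|$. On the side of a special leg, replace the ellipse by the line $\rr w_*$.

We claim that the choices can be made so that, for every $k$, the curves $\mathcal C_k^+$ and $\mathcal C^-_{k+1}$ cross transversally at a vector that is good for each ordinary leg involved. For a line and an ellipse this follows from Lemma \ref{good}.

For the other flights, choose the $\psi_k$ generically, so that the two ellipses are not homothetic. Such ellipses cross transversally when the ratio of their areas is near $1$, and a given direction is a crossing direction for at most one ratio. So the crossings are good for all but countably many ratios near $1$, and this is an open condition. Choose target areas near $1$ whose successive ratios have this property. Then take large integers $i_k$, of the required signs and parities, that approximate these ratios. This proves the claim.

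The curves are symmetric about the origin, so we can select a crossing whose first component has the sign $d_k$.

\emph{Step 3: the system.} By simultaneous Diophantine approximation, there is a sequence $\bar\mu\to0$ such that $\bar\mu^{i\omega_k}\to1$ for all $k$. Encounter $k$ will have
$$K_k=K+(\varsigma_kj_k-i_k)/2$$
passages, and angular momentum $\mu=\bar\mu e^{\psi/\omega_k}$. Its unknowns are $\psi,\varrho,\phi^-,\phi^+$, together with $p_j,\xi_j^-,\xi_j^+$ for $1\le j\le K_k$. A special encounter has one more unknown $\phi_*$. The block $E'$ consists of the following equations.
\begin{enumerate}
\item[(1)] $\xi_{\rm ex}^\pm(p_j,\mu)=\xi_j^\pm$ for all $j$.
\item[(2)] For $j<K_k$, the solutions from $p_j$ and $p_{j+1}$ have the same $(u,v)$ at the maximum of $r$ between them. We list the real parts first.
\item[(3)] A fixed smooth extension of $\zeta^-$, evaluated at $p_1$, has the coordinate $\hat\zeta=K^{-1/2}\varrho e^{i\phi^-}$. The $(K_k-1)$-th iterate of this point under $P_\psi$ has lifted argument $\phi^++2\pi\lfloor K\rho(\psi_k)/2\pi\rfloor$.
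\item[(4)] For a special encounter, $G=0$ at the first pericenter of the pair after the last passage.
\end{enumerate}

The pieces share $H$ and $\mu$. So by (1) and (2) they join, after rotations, into one solution. For an ordinary encounter the initial datum is its state at $p_1$. For a special one it is the event at the collision (4), with outgoing direction $\theta+(\bar\mu/K)^{1/2}\phi_*$ and outgoing total energy $-\Lambda$. There remain five more unknowns than equations per encounter, and we append \eqref{enceq}.

\emph{Step 4: the limit $\bar\mu\to0$, with $K$ fixed.} By Lemma \ref{pass}, equations (1) converge to $\Psi^\pm(p_j)=0$.

The real parts of (2) converge to the condition that the ejection solution $\xi_j^+$ matches the reversal of the ejection solution $\xi^-_{j+1}$. This has a nondegenerate zero at $\xi_j^+=\xi^-_{j+1}=0$. Indeed, by \eqref{convex}, at the maximum of $r$ the Jacobi field of the first family has $u_1\dot u_1>0$, and its reversal has $u_1\dot u_1<0$.

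The imaginary parts of (2), divided by $\bar\mu^{1/2}$, converge to $\zeta^-(p_{j+1})=P_\psi(\zeta^-(p_j))$, up to an invertible linear map. Equation (4) converges to the vanishing of a nonzero linear function of $\zeta^+(p_{K_k})$.

The equations $\Pi^\pm=0$ converge to those of Lemma \ref{legs}, in the variables $\xi_1^-$ and $\xi^+_{K_k}$. By the choice of $K_k$, the equation for $\Theta_k$ converges to the condition that the sum in \eqref{sum} equals $\pi i_k$. The limit of $\bar\mu^{-1/2}w_k^\pm$ is given by \eqref{wlim}, or by $K^{-1/2}\phi_*w_*$ on a special leg.

In this limit system the inner $\xi_j^\pm$ are determined nondegenerately. The two outer ones are determined by scalar equations that change sign. The $p_j$ are determined nondegenerately by $(\psi,\varrho,\phi^-)$. Up to sign, the degree is therefore that of the remaining equations in the unknowns $\psi,\varrho,\phi^\pm,\phi_*$.

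\emph{Step 5: the limit $K\to\infty$.} We apply Step 1 to these remaining equations. The last equation in (3), divided by $K$, converges to $\rho(\psi)=\rho(\psi_k)$. The rotation equation converges to $C_2(\psi)\varrho^2=\pi i_k$. Together they have the nondegenerate zero $(\psi_k,\varrho_k)$.

At these values, and after multiplication by $K^{1/2}$, equation (4) becomes $\cos(\phi^+-\text{const})=0$. The matching equations say that a point of $\mathcal C_k^+$ equals a point of $\mathcal C_{k+1}^-$, where the curves are parametrized by $\phi^\pm$ or $\phi_*$. By Step 2 this limit system has a nondegenerate zero.

Now apply Lemma \ref{deg} twice. First fix a large $K$, so that the system of Step 4 is essential. Then take $\bar\mu$ small, so that the system of Step 3 is essential.

At its zeros, the vectors $(K/\bar\mu)^{1/2}w_k^\pm$ are close to the chosen crossings. Since these are good, and by Lemma \ref{good} on special legs, property (i) holds. Let the middle interval consist of the passages and the excursions between them, extended to the event if there is one. In this interval $\Im u=O(K^{-1/2})+o(1)$, and outside it the motion converges to the collinear legs. At an event, the collision directions differ from $\theta$ by $o(1)$. This gives (ii) and (iii), and finishes the proof.
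\end{proof}

\end{document}
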